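\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bbP}{\mathbb P}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Failure of Self-Averaging for Fronts in I.I.D. Media]
{Failure of Self-Averaging for \\ Reaction-Diffusion Fronts in I.I.D. Media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the large-scale dynamics of a reaction-diffusion equation in an i.i.d.\ medium can be random. In each dimension $d\ge 2$ we construct an i.i.d.\ pure bistable reaction with uniformly positive spreading speeds and the following property. On a fixed open set, the rescaled solution starting from two balls is close to $0$ with probability bounded below, and close to $1$ with probability bounded below. The solutions do not converge along any sequence of scales, even weakly. The phenomenon persists under all small perturbations of the reaction.
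\end{abstract}

\maketitle

\section{Introduction}

Flames and phase boundaries in a random medium are commonly described by the equation
\begin{equation}\label{1.1}
u_t=\Delta u+f(x,u,\omega)
\end{equation}
on $(0,\infty)\times\R^d$. Here $0\le u\le1$, the parameter $\omega$ belongs to a probability space $(\Omega,\mathcal F,\bbP)$, and the \emph{reaction} $f$ is Lipschitz in $u$ and vanishes at $u=0,1$. Large scales are observed through $u_\eps(t,x,\omega):=u(\eps^{-1}t,\eps^{-1}x,\omega)$, which solves
\begin{equation}\label{1.2}
(u_\eps)_t=\eps\Delta u_\eps+\eps^{-1}f(\eps^{-1}x,u_\eps,\omega).
\end{equation}
Stochastic homogenization is a law of large numbers for \eqref{1.2}: if the initial data approximate the characteristic function of a set, then $u_\eps$ should have a deterministic limit as $\eps\to0$.

In several dimensions, and outside the KPP class, the main tool for proving this has been independence. Armstrong and Cardaliaguet \cite{AC} used a finite range of dependence to show that arrival times concentrate for a class of non-convex Hamilton-Jacobi equations. Zhang and Zlato\v s did so for pure ignition reactions in dimensions $d\le3$. They obtained homogenization for all open initial sets \cite{ZZ1}, and an algebraic rate for convex ones \cite{ZZ2}. Fischer and Ingmanns \cite{FI} recently treated forced mean curvature flow through sparse obstacles. For \emph{bistable} reactions, which model phase transitions as well as combustion with heat loss, there are one-dimensional results \cite{NR,Z1} and the conditional theory of Lin and Zlato\v s \cite{LZ}. The latter assumes that the transition zone between $u\approx0$ and $u\approx1$ has sub-ballistic width.

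Two obstructions to homogenization are well known. The first is long-range correlation. The counterexamples of Ziliotto \cite{Zi} and their successors \cite{FS,FFZ}, for Hamilton-Jacobi equations, contain coherent structures of arbitrarily large size. The second is splitting. A bistable front in a periodic medium may break into several fronts with different speeds \cite{Z1,GR}. This changes the form of the limit, but it involves no randomness. Neither obstruction answers the basic question whether independence of the medium forces \emph{some} deterministic large-scale behavior.

We show that it does not, in any dimension $d\ge2$. Our reactions satisfy the following hypotheses. The first says that the medium is i.i.d.

\smallskip
\begin{itemize}
\item[\textbf{(H1)}] $f$ is Lipschitz in $(x,u)$, uniformly in $\omega$. There is a half-open cube $Q$, of side $P$, such that the restrictions of $f(\cdot+Pj,\cdot,\omega)$ to $Q\times[0,1]$, with $j\in\Z^d$, are i.i.d.\ and take finitely many values.
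\end{itemize}
\smallskip

The second says that the reaction is pure bistable at every point.

\smallskip
\begin{itemize}
\item[\textbf{(H2)}] For each $(x,\omega)$ there is $\theta_{x,\omega}\in(0,1)$ such that $f(x,\cdot,\omega)$ is negative on $(0,\theta_{x,\omega})$ and positive on $(\theta_{x,\omega},1)$. There is $\theta_1>0$ such that $f(x,u,\omega)=-u$ for $u\le\theta_1$ and $f(x,u,\omega)=1-u$ for $u\ge1-\theta_1$.
\end{itemize}
\smallskip

The third excludes pinning. It implies that all sufficiently large initial data spread in every direction, at a speed bounded below uniformly in $\omega$.

\smallskip
\begin{itemize}
\item[\textbf{(H3)}] $f(x,u,\omega)\ge F_0(u)$ for a Lipschitz $F_0$ that satisfies \textbf{(H2)} and $\int_0^1F_0(u)\,du>0$.
\end{itemize}
\smallskip

As in \cite{ZZ2}, we write $B_r(A):=A+B_r(0)$ and $A^0_r:=A\setminus\overline{B_r(\partial A)}$.

\begin{theorem}\label{T.1}
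Let $d\ge2$ and $\delta\in(0,\frac12)$. There are a reaction $f$ satisfying \textbf{(H1)--(H3)}, a union $A$ of two disjoint open balls, a non-empty open set $O\subseteq(0,\infty)\times\R^d$, and $r_0,p_0,\eps_0,\eta_0>0$ such that the following holds. Let $u_\eps$ solve \eqref{1.2} with
\[
\tfrac12\chi_{A^0_{r_0}}\le u_\eps(0,\cdot,\omega)\le\chi_{B_{r_0}(A)}.
\]
\begin{itemize}
\item[(i)] For each $\eps\in(0,\eps_0)$ we have
\[
\bbP\left[u_\eps\le\delta\text{ on }O\right]\ge p_0
\qquad\text{and}\qquad
\bbP\left[u_\eps\ge1-\delta\text{ on }O\right]\ge p_0.
\]
\item[(ii)] For each sequence $\eps_j\to0$, almost surely both events in (i) occur for infinitely many of the $\eps_j$.
\item[(iii)] Both claims remain true if $f$ in \eqref{1.2} is replaced by any reaction $\tilde f$ with $\|\tilde f-f\|_\infty\le\eta_0$.
\end{itemize}
\end{theorem}

\noindent{\it Remarks.} 1. By (i), no limit in law of the $u_\eps$ in the weak-$*$ topology of $L^\infty$ is deterministic. So no deterministic effective evolution, of Hamilton-Jacobi type or otherwise, describes them. By (ii), no sequence $u_{\eps_j}$ converges weakly, almost surely or in probability, even to a random limit.

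\smallskip
2. The time at which the unscaled solution reaches the value $\frac12$ at the origin has fluctuations of order $\eps^{-1}$, which is the order of the distance traveled. In contrast, the fluctuation bounds in \cite{AC,ZZ1,ZZ2} are smaller than the distance by a power. In dimensions $2$ and $3$, the theorem shows that the results of \cite{ZZ1} have no analog for i.i.d.\ bistable reactions.

\smallskip
3. In (iii), $\tilde f$ need not be i.i.d.\ or stationary. Thus homogenization cannot be restored by smoothing $f$ or by adding a small amount of further disorder.

\smallskip
4. Our medium is stationary with respect to a lattice. A uniformly distributed shift makes it stationary and ergodic with respect to $\R^d$, as in \cite[Example 1.5]{ZZ1}, but the range of dependence is then finite only conditionally on the shift. The proof also uses that $A$ is not convex and that $f<0$ for small $u>0$. In particular, we do not settle whether pure ignition reactions with finite range of dependence homogenize when $d\ge4$.

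\smallskip

The mechanism is as follows. The medium contains thin one-way wires, along which a weak signal travels much faster than the main front. The wires follow coalescing random walks, so at distance $N$ from the front only a fraction $N^{-1/2}$ of them is active. Some wires run in one direction and some in the opposite one. The medium also contains a periodic array of igniters. Each of them starts a new flame when $2d-1$ particular wires next to it are active. We arrange that this has probability of order $N^{-d}$ between two fronts at distance of order $N$. The number of new flames in a region of volume $N^d$ is then of order one, and each of them grows to macroscopic size.

Several ingredients are borrowed. One-way propagation for bistable equations appears in \cite{BBC,DR}, and logic gates in reacting media go back at least to \cite{TS}. Coalescing walks and their duals are due to Arratia \cite{Ar} and T\'oth and Werner \cite{TW}, and the non-collision exponents used below are classical \cite{Fi}. We know of no earlier use of these exponents to carry microscopic randomness to the macroscopic scale in \eqref{1.1}.

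\subsection{Organization of the Paper}
Section \ref{S2} contains two deterministic estimates and the facts about coalescing walks that we need. We construct the reaction in Section \ref{S3} and prove Theorem \ref{T.1} in Section \ref{S4}.

\section{Preliminaries and Notation}\label{S2}

We let $\gamma:=10^{-5}$, $\sigma(x):=x_1+x_2$, and $e:=(\frac12,\frac12,0,\dots,0)$, so that $\sigma(e)=1$. It will be convenient to work with $v=Vu$ for a large constant $V$.

\subsection{Deterministic Estimates}
Away from the wires and igniters, the reaction for $v$ will be
\[
G_V(v):=\min\{\gamma,\ V-v,\ |v-1|-1\}.
\]
This function is $1$-Lipschitz and has zeros $0,2,V$. It equals $-v$ on $[-\gamma,1]$, and $\max\{-1,-v\}\le G_V(v)\le\gamma$ on $[0,V]$.

\begin{lemma}\label{L.1}
There are $V_0,R_1>0$, depending only on $d$, such that for each $V\ge2V_0$ there are $c_0,t_0>0$ with the following property. If $0\le v\le V$ satisfies $v_t-\Delta v\ge G_V(v)-\frac\gamma2$ and $v(s,\cdot)\ge V_0$ on $B_{R_1}(x_0)$, then $v(s+t,\cdot)\ge V-1$ on $B_{c_0t}(x_0)$ for all $t\ge t_0$.
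\end{lemma}

\begin{proof}
We use the spreading theorem of Aronson and Weinberger \cite{AW}. Let $F\in C^1([\alpha,\beta])$ vanish at $\alpha<\theta<\beta$, be negative on $(\alpha,\theta)$ and positive on $(\theta,\beta)$, and satisfy $F'(\alpha),F'(\beta)<0$ and $\int_\alpha^\beta F>0$. Then there is $c>0$ such that for each $b\in(\theta,\beta)$ and all large $R$, the solution to $w_t=\Delta w+F(w)$ that starts from $b$ on $B_R(0)$ and from $\alpha$ elsewhere satisfies $\inf_{B_{ct}(0)}w(t,\cdot)\to\beta$. By comparison with a smooth minorant, the same holds for piecewise linear $F$.

Let $V_0:=10/\gamma$. The theorem applies to $G_V-\frac\gamma2$ on $[-\frac\gamma2,V-\frac\gamma2]$ whenever $V\ge2V_0$. Let $R_1$ be the radius it gives for $G_{2V_0}-\frac\gamma2$ and $b=V_0$. Since $G_V\ge G_{2V_0}$, we get $v\ge V_0$ on any prescribed ball around $x_0$ after a time that does not depend on $v$. Now apply the theorem to $G_V-\frac\gamma2$.
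\end{proof}

Signals will be transmitted by the operator $\partial_t-\Delta+1$. Let
\[
K_t(x):=\int_0^t(4\pi s)^{-d/2}e^{-s-|x|^2/4s}\,ds,\qquad U_t:=2K_t*\chi_{B_r(0)},
\]
with $K_t:=0$ for $t\le0$, and write $K:=K_\infty$ and $U:=U_\infty$. Then $U_t$ increases with $t$ and solves $(\partial_t-\Delta+1)U_t=2\chi_{B_r(0)}\chi_{\{t>0\}}$. The functions $K$ and $U$ are radially decreasing, and $K$ is integrable. We fix $r\in(0,\frac1{100}]$ so small that $U(0)\le\frac\gamma4$.

\begin{lemma}\label{L.2}
If $\ell\ge1$ is large enough, then the following hold with $w_0:=U(\ell e_1)$ and $w_1:=U(4d\ell e_1)$.
\begin{itemize}
\item[(a)] $2\sum_{y\in\Z^d}U(x-\ell y)\le\gamma$ for all $x\in\R^d$.
\item[(b)] If $\ell-r\le|x|\le\ell+r$, then
\[
U(x)\le1.05\,w_0,\qquad U_{\ell/1.9}(x)\ge0.95\,w_0,\qquad U_{\ell/2.1}(x)\le\frac{w_0}{100d}.
\]
\item[(c)] If $|x|\le r$, then, with sums over $y\in\Z^d$,
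\[
2\sum_{|y|>1}U(x-\ell y)\le\frac{w_0}{20}\qquad\text{and}\qquad 2\sum_{|y|>4d}U(x-\ell y)\le\frac{w_1}{10}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
It is classical that $|x|^{(d-1)/2}e^{|x|}K(x)$ has a positive limit as $|x|\to\infty$. For $|x|>r$, the value $U(x)/(2|B_r|)$ lies between the values of $K$ at the radii $|x|\pm r$. This gives (a), because at most one point $\ell y$ is closer than $\frac\ell2$ to $x$. It also gives (c), because $|y|>j$ implies $|y|\ge\sqrt{j^2+1}$ for integers $j$.

For $x$ as in (b), we find that $U(x)/w_0$ lies between $e^{-3r}-o(1)$ and $e^{3r}+o(1)$. The function $s+|x|^2/4s$ has its minimum $|x|$ only at $s=|x|/2$. So when $|x|=\ell+O(1)$, the times $s\notin[\frac\ell{2.1},\frac\ell{1.9}]$ contribute $O(e^{-(1+c)\ell})$ to $K(x)$, for some $c>0$. This proves (b).
\end{proof}

We fix such an $\ell$. Note that $w_1\le w_0\le\gamma$.

\subsection{Coalescing Random Walks}\label{S2.2}
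Let $\xi_z$, for $z\in\Z^2$, be independent and uniformly distributed on $\{e_1,e_2\}$. The \emph{primal} graph has the vertices $z$ and the directed edges $z\to z+\xi_z$. The \emph{dual} graph has the vertices $z^*:=z+(\frac12,\frac12)$ and the directed edges $z^*\to z^*-\xi_z$. We call $x_1+x_2$ the \emph{level} of a vertex $x$, and $x_1-x_2$ its \emph{position}. Primal paths go up in level and dual paths go down. On each level, primal and dual vertices alternate. A vertex has \emph{depth at least $n$} if some path with $n$ edges ends at it.

The positions of two primal paths that start on the same level are independent simple random walks until they meet, and coincide afterwards. The same is true for dual paths. A primal edge and a dual edge never cross. Indeed, the edge leaving $z$ could only be crossed by the edge leaving $z^*$, and these two are parallel. This yields the following \emph{duality}.

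\smallskip
\emph{The vertex $z^*$ has depth at least $n$ if and only if the primal paths from its two neighbors $z+e_1$ and $z+e_2$ on its level do not meet in $n$ steps. In that case, the path from any dual vertex that lies between them after $n$ steps passes through $z^*$. The same holds with the two graphs exchanged.}
\smallskip

Consider two independent simple random walks $X,Y$ with $Y_0-X_0\in2\mathbb N$. At each step, exactly one of $D:=\frac{Y-X}2$ and $S:=\frac{X+Y}2$ changes, by $\pm1$. Given the whole path of $D$, the process $S$ is a simple random walk that moves only when $D$ does not. Let
\[
\pi_j:=\bbP[D_n-D_0=j]=4^{-n}\binom{2n}{n+j},
\]
and recall that $\frac12n^{-1/2}\le\pi_0\le n^{-1/2}$. By the reflection principle, the probability that $D$ avoids $0$ for $n$ steps is
\begin{equation}\label{2.1}
\pi_0+\pi_1\quad\text{if }D_0=1,\qquad\text{and}\qquad\pi_0+2\pi_1+\pi_2\quad\text{if }D_0=2.
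\end{equation}

\begin{lemma}\label{L.3}
Any given vertex has depth at least $n$ with probability at most $2n^{-1/2}$. The three vertices $z+e_1,z+e_2,z^*$ all have depth at least $n$ with probability at most $8n^{-2}$.
\end{lemma}

\begin{proof}
The first claim follows from duality and \eqref{2.1}. Both $z+e_1$ and $z+e_2$ have depth at least $n$ precisely when the dual paths from three consecutive dual vertices remain distinct for $n$ steps. The outer two of these paths are distinct if and only if at least one adjacent pair is. So by inclusion-exclusion and \eqref{2.1}, this event has probability
\[
2(\pi_0+\pi_1)-(\pi_0+2\pi_1+\pi_2)=\pi_0-\pi_2=\frac{(4n+2)\,\pi_0}{(n+1)(n+2)}\le4n^{-3/2}.
\]
It depends only on the $\xi_w$ with $w$ on or below the level of $z$. The depth of $z^*$ depends only on the $\xi_w$ with $w$ above that level. The second claim follows.
\end{proof}

The next lemma shows that these exponents are attained. The first part says that an event of probability $n^{-2}$ does occur among $n^2$ sites.

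\begin{lemma}\label{L.4}
Let $\beta\in(0,\frac1{10}]$ and $L\in\mathbb N$, and let $\mathcal B_\pm:=B_{3\beta n}(\pm11ne)\subseteq\R^2$. There is $c>0$ such that the following hold for all large $n\in\R$.
\begin{itemize}
\item[(a)] With probability at least $c$, there is $z\in L\Z^2$ with $|z|\le2\beta n$ such that $z+e_1$ and $z+e_2$ lie on primal paths starting in $\mathcal B_-$, and $z^*$ lies on a dual path starting in $\mathcal B_+$.
\item[(b)] For each $z\in\Z^2$ with $|z|\le2\beta n$, the probability that $z^*$ lies on a dual path starting in $\mathcal B_+$ is at least $cn^{-1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $D_0=1$ and $j:=\lceil12n\rceil$. By \eqref{2.1}, $D$ avoids $0$ for $j$ steps with probability at least $\frac12j^{-1/2}$. It reaches $\lceil4\sqrt j\,\rceil$ before $0$ with probability at most $\frac14j^{-1/2}$. Given $D$, Kolmogorov's inequality shows that $S$ stays within $2\sqrt j$ of $S_0$ for $j$ steps with probability at least $\frac34$. Hence
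\begin{equation}\label{2.2}
\bbP\left[X,Y\text{ do not meet and stay within }25\sqrt n\text{ of }S_0\text{ for }j\text{ steps}\right]\ge cn^{-1/2}.
\end{equation}
We apply this to the paths from $z+e_1$ and $z+e_2$. Duality, used at the level $\lfloor11n\rfloor$, gives (b).

For (a), start two primal paths on the level $-\lfloor11n\rfloor$ with $D_0=\lceil\sqrt n\,\rceil$, and consider three consecutive requirements.

First, $D$ stays below $2\sqrt n$ until it first equals $1$, this happens on a level in $[-\beta n,0]$, and $|S-S_0|\le7\sqrt n$ up to then. By Donsker's theorem for $D$ and Kolmogorov's inequality for $S$, this has probability bounded below. The paths are now at $z'+e_1$ and $z'+e_2$ for some $z'\in\Z^2$.

Second, they make at most $2L$ prescribed parallel steps, which bring them to $z+e_1$ and $z+e_2$ with $z\in L\Z^2$. This has conditional probability at least $16^{-L}$.

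Third, from there on the event in \eqref{2.2} occurs.

All three requirements are met with probability at least $cn^{-1/2}$. This event is determined by the $\xi_w$ whose positions are within $40\sqrt n$ of $S_0$. The positions in $[-\beta n,\beta n]$ contain at least $c\sqrt n$ disjoint strips of this kind, and the corresponding events are independent. So one of them occurs with probability bounded below. By duality, it implies the event in (a).
\end{proof}

\section{Construction of the Reaction}\label{S3}

We first build a network in $\Z^d$, and then turn it into a reaction. Let $m:=20d$, and let $L\ge4$ be an integer. It will be chosen last, and \emph{no constant in this section other than $P:=\ell mL$ depends on it}.

\subsection{The Network}
If $d\ge3$, a \emph{sheet} is a plane $\Z^2\times\{y+(2j,0,\dots,0)\}$ with $y\in mL\Z^{d-2}$ and $0\le j\le2d-4$. The $2d-3$ sheets with the same $y$ form a \emph{stack}, and the one with $j=0$ is its \emph{base}. If $d=2$, there is one stack, which consists of the base sheet $\Z^2$.

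Each sheet carries an independent copy of the two graphs from Section \ref{S2.2}, and $\omega$ is the collection of all their variables $\xi_z$. In each sheet we declare the following sites to be \emph{burners}; we omit the last $d-2$ coordinates.
\begin{itemize}
\item For each primal or dual vertex $\zeta$, the \emph{cross} formed by the sites $m\zeta+je_i$ with $i=1,2$ and $|j|\le\frac m2-2$. We call $m\zeta$ the \emph{center} of $\zeta$.
\item For each edge $\zeta\to\zeta+e'$, the three sites $m\zeta+je'$ with $j=\frac m2-1,\frac m2,\frac m2+1$. They are, in this order, the \emph{booster}, the \emph{valve}, and the \emph{outlet} of the edge.
\item In base sheets only, and for each $z\in L\Z^2$, the two \emph{spurs} formed by the sites $mz^*+(j,-2)$ and by the sites $mz^*+(-2,j)$, with $2\le j\le\frac m2-1$. They prolong the crosses of $z+e_1$ and $z+e_2$, respectively.
\end{itemize}
For each $z$ as in the last item, the site $p:=mz^*+(1,1)$ of the base sheet is an \emph{igniter}. It is not a burner. Its $2d-1$ \emph{inputs} are the vertices $z+e_1$ and $z+e_2$ of the base sheet, together with the vertex $z^*$ of every sheet in the stack.

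A burner $y$ has a \emph{strength} $q(y)$ and a \emph{threshold} $k(y)$. We let $q=2$ for boosters and $k=2$ for valves; all other strengths and thresholds are $1$. Thus a valve can be set off by its booster but not by its outlet. The \emph{star} of a vertex consists of its cross, its spur if it has one, the booster and valve of its outgoing edge, and the outlets of its incoming edges. On a star, $\sigma$ differs from its value at the center by at most $\frac m2$.

Primal and dual edges do not cross, and distinct sheets are at distance at least $2$. The definitions therefore give the following two facts.

\smallskip
\begin{itemize}
\item[(N1)] Two burners at distance $1$ either belong to the same star, or are the valve and the outlet of one edge.
\item[(N2)] Let $\mathcal D_p$ be the set of burners at distance at most $4d$ from the igniter $p$. It is contained in the union of the spurs of the two primal inputs of $p$ and the crosses of its $2d-3$ dual inputs, and it meets each of these $2d-1$ sets. The set $\mathcal D_p-p$ does not depend on $p$, $\omega$, or $L$.
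\end{itemize}
\smallskip

For (N2), note that the spurs come within $\sqrt{10}$ of $p$, and the crosses of the dual inputs within $4d-7$. All other crosses and spurs, and all boosters, valves, and outlets, are at distance at least $\frac m2-2>4d$.

\subsection{The Reaction}
Let
\[
\eta:=\frac{w_1}{100}\qquad\text{and}\qquad W:=\sum_{y\in\mathcal D_p}U(\ell p-\ell y).
\]
Each term in this sum is at least $w_1$, and $W\le\gamma$. Choose $r'\in(0,r)$ so close to $r$ that $U'_t:=2K_t*\chi_{B_{r'}(0)}$ satisfies
\begin{equation}\label{3.1}
0\le U_t-U'_t\le\eta/|\mathcal D_p|\qquad\text{on $\R^d$, for all $t$.}
\end{equation}
Choose $r_*\in(0,r)$ so small that
\begin{equation}\label{3.2}
\sum_{y\in\mathcal D_p}|U(x-\ell y)-U(\ell p-\ell y)|\le\eta\qquad\text{for }x\in B_{r_*}(\ell p).
\end{equation}
Next choose $\Lambda\ge4$ so large that
\begin{equation}\label{3.3}
\Lambda K_1*\chi_{B_{r_*/2}(0)}\ge V_0+1\qquad\text{on }B_{R_1}(0).
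\end{equation}
Finally, let $V:=\max\{2V_0,\Lambda+2,\delta^{-1}\}$ and $G:=G_V$, and take $c_0,t_0$ from Lemma \ref{L.1}.

To each burner and igniter we assign a ball, its \emph{spot}, and a smaller concentric ball, its \emph{core}. We also define functions $a,\theta$ on $\R^d$, both depending on $\omega$, by the following table.
\[
\begin{array}{l|c|c|c|c}
&\text{spot}&\text{core}&a\text{ on the spot}&\theta\text{ on the core}\\ \hline
\text{burner }y&B_r(\ell y)&B_{r'}(\ell y)&2q(y)&(k(y)-\frac12)w_0\\
\text{igniter }p&B_{r_*}(\ell p)&B_{r_*/2}(\ell p)&\Lambda&W-\frac12w_1
\end{array}
\]
Between a core and the boundary of its spot, $\theta$ increases linearly in the radial direction to the value $V$. Outside all spots we let $a:=0$ and $\theta:=V$. With $h(s):=\min\{1,s_+\}$, define
\[
g(x,v,\omega):=G(v)+a(x)\,h\!\left(\frac{v-\theta(x)}\eta\right)h(V-1-v),\qquad f(x,u,\omega):=\frac{g(x,Vu,\omega)}V.
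\]
We suppress $\omega$ from now on. The function $g$ is Lipschitz in $v$ with constant $M:=1+\Lambda+\Lambda/\eta$. It satisfies
\begin{equation}\label{3.4}
G(v)\le g(x,v)\le G(v)+a(x),\quad\text{with }g(x,v)=G(v)\text{ if }v\le\theta(x)\text{ or }v\ge V-1.
\end{equation}
For $v\in[0,V]$ we also have
\begin{equation}\label{3.5}
g(x,v)+v\ge0,\qquad\text{and}\qquad g(x,v)+v\ge a(x)\quad\text{if }v\ge\theta(x)+\eta.
\end{equation}
Indeed, for $v\le V-2$ this follows from $G(v)\ge-v$, and for $v\ge V-2$ from $G(v)\ge0$ and $V-2\ge\Lambda$.

\begin{lemma}\label{L.5}
The reaction $f$ satisfies \textbf{(H1)--(H3)}.
\end{lemma}

\begin{proof}
The function $\theta$ is Lipschitz. The second term in $g$ vanishes wherever $\theta\ge V-1$, so in particular near the discontinuities of $a$. Hence $f$ is Lipschitz. Crosses, spurs, and igniters are deterministic and $mL\Z^d$-periodic. The variable $\xi_z$ only determines the burners within distance $1$ of $mz+(\frac m2,0)$ and of $mz+(0,\frac m2)$ in its sheet. So \textbf{(H1)} holds with $Q:=\ell[-2,mL-2)^d$.

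Since $\theta\ge\frac12w_1$, we have $g=-v$ near $v=0$ and $g=V-v$ near $v=V$, uniformly in $x$. If $\theta(x)\ge2$, then $g(x,\cdot)$ has the same sign as $G$. If $\theta(x)<2$, then $a(x)\ge2$. In this case $g(x,\cdot)$ is negative on $(0,\theta(x)]$, strictly increasing on $[\theta(x),\theta(x)+\eta]$, and positive on $[\theta(x)+\eta,V)$. This proves \textbf{(H2)}, and \textbf{(H3)} holds with $F_0(u):=G(Vu)/V$.
\end{proof}

\section{Proof of Theorem \ref{T.1}}\label{S4}

Let $A:=B_{1/2}(11e)\cup B_{1/2}(-11e)$, $r_0:=\frac15$, and $\eta_0:=\eta/V$. Let
\[
\rho:=\min\left\{\tfrac1{10},\tfrac{c_0}4\right\}\qquad\text{and}\qquad O:=(6.5,7)\times B_\rho(0).
\]
We prove (i) and (ii) directly for any $\tilde f$ as in (iii). Write $N:=\eps^{-1}$ and $n:=N/(\ell m)$; below, $N$ is always assumed to be large. The function $v(t,x):=Vu_\eps(\eps t,\eps x)$ takes values in $[0,V]$ and satisfies
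\begin{equation}\label{4.1}
|v_t-\Delta v-g(x,v)|\le\eta,
\end{equation}
\begin{equation}\label{4.2}
v(0,\cdot)\ge V_0\ \text{ on }B_{0.3N}(\pm11Ne),\qquad v(0,\cdot)=0\ \text{ on }\{|\sigma|\le10N\}.
\end{equation}
Since $V\ge\delta^{-1}$, we need to produce events on which $v\le1$, respectively $v\ge V-1$, throughout $NO$.

We say that a vertex with center $y$ is \emph{located} at $\ell y\in\R^d$, and we let $s(\zeta)$ be the value of $\sigma$ at the location of the vertex $\zeta$. It remains to choose $L$. Let $\lambda:=\frac1{80}$, and fix $R_0$ with $e^{\lambda R_0}\ge\max\{V,2/\eta\}$. Let $R:=R_0+4\ell m$ and $C_1:=7M+9$. None of these depends on $L$, so we can fix $L$ such that
\begin{equation}\label{4.3}
L\ge12C_1\qquad\text{and}\qquad P\ge4R.
\end{equation}

\subsection{Proof of the ``Upper Bound''}
Call a primal vertex \emph{reachable} if it lies on a path that starts at a vertex with $s\le-9N$. Call a dual vertex \emph{reachable} if it lies on a path that starts at a vertex with $s\ge9N$. Let $Q_N:=(-C_1N,C_1N)^d$. Let $\mathcal C_N$ be the event that every igniter $p$ whose spot meets $Q_N$, and which has $|\sigma(\ell p)|\le6N$, has an input that is not reachable.

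A reachable input of such an igniter has depth at least $n$. The sheets are independent, so by Lemma \ref{L.3} all the inputs are reachable with probability at most
\[
8n^{-2}\,(2n^{-1/2})^{2d-4}=\tfrac12\,4^dn^{-d}.
\]
Each period cube contains one igniter, so at most $(3C_1n/L)^d$ spots of igniters meet $Q_N$. Now \eqref{4.3} gives
\begin{equation}\label{4.4}
\bbP[\mathcal C_N]\ge\tfrac12.
\end{equation}
We will show that
\begin{equation}\label{4.5}
v\le1\ \text{ on }[0,7N]\times B_N(0)\qquad\text{whenever $\mathcal C_N$ occurs.}
\end{equation}
To this end we construct a supersolution on $[0,7N]\times Q_N$. It has one term for the two main fronts and one for the wires.

\smallskip
\emph{The main fronts.} These are slow, but they may be accelerated each time they pass an igniter. We account for this by letting the barrier jump over the igniters. Let $Z:=P\Z+(-R,R)$, and pick $X(0)\in[10N-R_0-P,\,10N-R_0]\setminus Z$. Let $X(t)$ decrease with speed $\frac1{20}$, except that it jumps across each component of $Z$ upon reaching it. We take $X$ to be right-continuous. Then $X(t)\notin Z$ for all $t$. Since $P\ge4R$, for $t\le7N$ we have
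\[
X(t)\ge X(0)-\tfrac t{10}-P\ge9.2N.
\]
Let
\[
\Phi(t,x):=e^{\lambda(\sigma(x)-X(t))}+e^{\lambda(-\sigma(x)-X(t))}.
\]
This function increases at the jumps of $X$, and between them
\begin{equation}\label{4.6}
\Phi_t-\Delta\Phi=\left(\tfrac\lambda{20}-2\lambda^2\right)\Phi=\tfrac1{3200}\Phi\ge6\gamma\Phi.
\end{equation}
Moreover,
\begin{equation}\label{4.7}
\Phi\ge V\ \text{ if }|\sigma|\ge X(t)+R_0,\qquad\text{and}\qquad\Phi\le\eta\ \text{ if }|\sigma|\le X(t)-R_0.
\end{equation}
In particular, $\Phi(0,\cdot)\ge v(0,\cdot)$ by \eqref{4.2}.

\smallskip
\emph{The wires.} We assign to each burner $y$ a switch-on time $\tau(y):=\min\{\tau_1(y),\tau_2(y)\}$. If $y$ belongs to the star of a primal vertex $\zeta$, let
\begin{align*}
\tau_1(y)&:=\min\{t\ge0\,|\,X(t)\le s(\zeta)+R_0+\ell m\},\\
\tau_2(y)&:=\begin{cases}(\sigma(\ell y)+9N)_+/2.1&\text{if $\zeta$ is reachable,}\\ \infty&\text{otherwise.}\end{cases}
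\end{align*}
For dual vertices we use the same formulas with $-s$ and $-\sigma$ in place of $s$ and $\sigma$. Thus $\tau_2$ accounts for signals sent by the front behind the wire, and $\tau_1$ for the arrival of the front ahead of it. Let
\[
\Psi(t,x):=\sum_{y\text{ burner}}q(y)\,U_{t-\tau(y)}(x-\ell y).
\]
Then $0\le\Psi\le\gamma$ by Lemma \ref{L.2}(a). Also $\Psi_t-\Delta\Psi+\Psi=J$, where $J(t,x)$ equals $a(x)$ on the spots of the burners with $\tau(y)<t$, and vanishes elsewhere.

We claim that on $\mathcal C_N$, the function $w:=\Psi+\Phi+\eta$ satisfies
\begin{equation}\label{4.8}
w_t-\Delta w\ge g(x,w)+\eta\qquad\text{a.e.\ in $(0,7N)\times Q_N$, between the jumps of $X$.}
\end{equation}
The left-hand side equals $J+(\Phi_t-\Delta\Phi-\Psi)$. We first note that
\begin{equation}\label{4.9}
\Phi_t-\Delta\Phi-\Psi\ge G(w)+\eta.
\end{equation}
Indeed, if $w\le1$, then the right-hand side is $-\Psi-\Phi$. If $w>1$, then $\Phi\ge\frac12$, so by \eqref{4.6} the left-hand side is at least $2\gamma\ge G(w)+\eta$. In view of \eqref{3.4}, it remains to verify the following two statements.

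\smallskip
\emph{Claim 1. If $y$ is a burner, $t<\tau(y)$, and $t\le7N$, then $w(t,\cdot)\le\theta$ on the spot of $y$.}
\smallskip

By symmetry we may assume that $y$ belongs to the star of a primal vertex $\zeta$. From $t<\tau_1(y)$ we get $\sigma\le X(t)-R_0$ on the spot. From $\tau_2(y)>0$ we get $s(\zeta)>-9N$ or $\sigma(\ell y)>-9N$. In both cases $\sigma\ge-9N-\ell m\ge-X(t)+R_0$ on the spot. So $\Phi\le\eta$ there, by \eqref{4.7}.

Let $y'$ be a burner with $|y'-y|=1$. Assume first that $y'$ belongs to the star of $\zeta$, or is the valve of an edge $\zeta'\to\zeta$. In the latter case $s(\zeta')<s(\zeta)$, and $\zeta$ is reachable if $\zeta'$ is. So in both cases $\tau_1(y')\ge\tau_1(y)$ and $\tau_2(y')\ge\tau_2(y)-\frac\ell{2.1}$, which gives $t-\tau(y')<\frac\ell{2.1}$. By Lemma \ref{L.2}(b), all such $y'$ together contribute at most $0.04w_0$ to $\Psi$ on the spot of $y$.

By (N1), the only other possibility is that $y$ is a valve and $y'$ is its outlet. Then $k(y)=2$, and $y'$ contributes at most $1.05w_0$. The burner $y$ itself contributes nothing, and by Lemma \ref{L.2}(c) all remaining burners contribute at most $0.05w_0$. Hence
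\[
w\le1.05\,(k(y)-1)\,w_0+0.09w_0+2\eta\le\left(k(y)-\tfrac12\right)w_0\le\theta.
\]

\smallskip
\emph{Claim 2. Assume that $\mathcal C_N$ occurs. If the spot of an igniter $p$ meets $Q_N$ and $t\le7N$, then either $w(t,\cdot)\ge V$ on this spot or $w(t,\cdot)\le\theta$ on it.}
\smallskip

On the spot, $|\sigma|$ is within $2\ell m$ of $P\Z$. Since $X(t)\notin Z$, either $|\sigma|\ge X(t)+R_0$ on the whole spot, or $|\sigma|\le X(t)-R_0-2\ell m$ on the whole spot. In the first case $w\ge V$ by \eqref{4.7}.

In the second case $\Phi\le\eta$ on the spot. Each input $\zeta$ of $p$ has $s(\zeta)=\sigma(\ell p)-2\ell$, so also $\tau_1(y)>t$ for all $y\in\mathcal D_p$. Suppose that $\tau_2(y)\le t$ for all $y\in\mathcal D_p$. Then all inputs of $p$ are reachable, by (N2). Moreover, $\sigma(\ell y)\le2.1t-9N\le5.7N$ for the primal burners in $\mathcal D_p$, and $\sigma(\ell y)\ge-5.7N$ for the dual ones. Thus $|\sigma(\ell p)|\le6N$, which is impossible on $\mathcal C_N$.

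So some burner in $\mathcal D_p$ has $\tau(y)>t$ and does not contribute to $\Psi$. Now \eqref{3.2} and Lemma \ref{L.2}(c) show that on the spot,
\[
w\le(W-w_1+\eta)+\tfrac1{10}w_1+2\eta\le W-\tfrac12w_1\le\theta.
\]
This proves Claim 2, and with it \eqref{4.8}.

\smallskip
To handle the boundary of $Q_N$, let
\[
\Phi_\infty(t,x):=Ve^{(M+1)t-C_1N}\sum_{i=1}^d\left(e^{x_i}+e^{-x_i}\right).
\]
Then $(\partial_t-\Delta)\Phi_\infty=M\Phi_\infty$, so $w+\Phi_\infty$ also satisfies \eqref{4.8}. It dominates $v$ at $t=0$ and on $\partial Q_N$. We apply the comparison principle successively between the jumps of $X$, and obtain $v\le w+\Phi_\infty$ on $[0,7N]\times Q_N$. On $[0,7N]\times B_N(0)$ we have $w\le\gamma+2\eta$ and $\Phi_\infty\le2dVe^{-N}$. This proves \eqref{4.5}.

\subsection{Proof of the ``Lower Bound''}
Call a primal vertex \emph{lit} if it lies on a path that starts at a vertex located in $B_{N/10}(-11Ne)$. Call a dual vertex \emph{lit} if it lies on a path that starts at a vertex located in $B_{N/10}(11Ne)$. Let $\mathcal H_N$ be the event that all inputs of some igniter $p$ with $|\ell p|\le\rho N$ are lit.

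We apply Lemma \ref{L.4} with $\beta:=\rho/5$. Consider a stack whose base is at distance at most $\beta mn$ from the origin of $\Z^d$. With probability at least $c$, its base sheet contains a site $z$ as in part (a) of the lemma; we pick the first one in some fixed order. The other $2d-4$ sheets of the stack are independent of the base and of each other. So with conditional probability at least $(cn^{-1/2})^{2d-4}$, the event in part (b) occurs for this $z$ in all of them. In that case $\mathcal H_N$ occurs, because $3\beta<\rho$ and $4\beta<\frac1{10}$.

Each such stack therefore produces $\mathcal H_N$ with probability at least $c'n^{2-d}$, for some $c'>0$. The stacks are independent, and there are at least $c''n^{d-2}$ of them. Hence there is $p_1>0$ such that for all large $N$,
\begin{equation}\label{4.10}
\bbP[\mathcal H_N]\ge p_1.
\end{equation}
We will show that
\begin{equation}\label{4.11}
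v\ge V-1\ \text{ on }[6.5N,\infty)\times B_{\rho N}(0)\qquad\text{whenever $\mathcal H_N$ occurs.}
\end{equation}

Say that a burner or an igniter \emph{burns from time $t_1$} if $v\ge\theta+\eta$ on its core at all times $t\ge t_1$. Assume that some burners $y$ burn from times $t_y$. By \eqref{4.1} and \eqref{3.5}, $v_t-\Delta v+v$ is at least $-\eta$ everywhere, and at least $2q(y)-\eta$ on the core of $y$ after time $t_y$. Duhamel's formula gives
\begin{equation}\label{4.12}
v(t,x)\ge\sum_yq(y)\,U'_{t-t_y}(x-\ell y)-\eta.
\end{equation}

Let $y,y'$ be burners with $|y-y'|=1$ and $q(y')\ge k(y)$, and let $y'$ burn from time $t_1$. By \eqref{4.12}, \eqref{3.1}, and Lemma \ref{L.2}(b), for $t\ge t_1+\frac\ell{1.9}$ we have
\[
v\ge0.95\,q(y')\,w_0-3\eta\ge\left(k(y)-\tfrac12\right)w_0+\eta
\]
on the core of $y$. So $y$ burns from time $t_1+\frac\ell{1.9}$.

The condition $q(y')\ge k(y)$ holds at each of the $m$ steps from the center of a vertex, along its outgoing edge, to the next center. It also holds at each step within a cross or a spur. Therefore burning travels along every primal or dual path, and takes time at most $\frac1{1.9}$ per unit change of $s$. Once the center of a vertex burns, its whole cross and spur burn after an additional time that is bounded independently of $N$.

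By \eqref{3.4}, \eqref{4.1}, and $\eta\le\frac\gamma2$, Lemma \ref{L.1} applies to $v$. Together with \eqref{4.2}, it shows that $v\ge V-1$ on $B_{N/5}(\pm11Ne)$ for all $t\ge t_0$. So all burners whose spots lie in these balls burn from time $t_0$.

Now assume that $\mathcal H_N$ occurs, and let $p$ be the corresponding igniter. Along the paths that light its inputs, $s$ changes by at most
\[
\left(11+\tfrac{\sqrt2}{10}+\sqrt2\rho\right)N+2\ell\le11.3N.
\]
Since $11.3/1.9<5.95$, it follows from (N2) that all burners in $\mathcal D_p$ burn from time $5.95N$. We have $U'_\infty-U'_t\le2e^{-t}$. So \eqref{4.12}, \eqref{3.1}, and \eqref{3.2} show that on the core of $p$, for $t\ge5.96N$,
\[
v\ge W-4\eta\ge W-\tfrac12w_1+\eta.
\]
Thus $p$ burns from time $5.96N$. Then \eqref{3.5}, Duhamel's formula, and \eqref{3.3} give $v(6N,\cdot)\ge V_0$ on $B_{R_1}(\ell p)$. By Lemma \ref{L.1}, $v(t,\cdot)\ge V-1$ on $B_{c_0N/2}(\ell p)$ for all $t\ge6.5N$. This ball contains $B_{\rho N}(0)$, because $|\ell p|\le\rho N$ and $\rho\le\frac{c_0}4$. This proves \eqref{4.11}.

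\subsection{Conclusion}
Claim (i), with $p_0:=\min\{p_1,\frac12\}$, follows from \eqref{4.4}, \eqref{4.5}, \eqref{4.10}, and \eqref{4.11}.

For (ii), fix a finite set $\mathcal I$ of pairs consisting of a sheet and a site $z\in\Z^2$. Let $\mathcal F_{\mathcal I}$ be the $\sigma$-algebra generated by the corresponding variables $\xi_z$. Let $\mathcal G_N$ be the event that none of the corresponding vertices $z$ and $z^*$ is reachable. For large $N$, any of them that is reachable has depth at least $n$. So $\bbP[\mathcal G_N]\to1$ by Lemma \ref{L.3}.

The sets of reachable and of lit vertices are obtained by following the edges that leave reachable vertices. On $\mathcal G_N$, they therefore do not change when the variables indexed by $\mathcal I$ are altered. Hence both $\mathcal C_N\cap\mathcal G_N$ and $\mathcal H_N\cap\mathcal G_N$ are independent of $\mathcal F_{\mathcal I}$.

Let $N_j:=\eps_j^{-1}$, let $E_j$ be either $\mathcal C_{N_j}$ for all $j$ or $\mathcal H_{N_j}$ for all $j$, and let $E:=\limsup_jE_j$. Then almost surely
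\[
\bbP[E\,|\,\mathcal F_{\mathcal I}]\ge\limsup_{j\to\infty}\bbP[E_j\cap\mathcal G_{N_j}\,|\,\mathcal F_{\mathcal I}]=\limsup_{j\to\infty}\bbP[E_j\cap\mathcal G_{N_j}]\ge p_0.
\]
As $\mathcal I$ increases to the set of all pairs, the left-hand side converges almost surely to $\chi_E$, by L\'evy's zero-one law. So $\bbP[E]=1$, and (ii) follows from \eqref{4.5} and \eqref{4.11}. Since we only used the equation through \eqref{4.1}, claim (iii) is proved as well. \qed

\end{document}
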